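\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\nd}{{\circ}\!-\!}
\newcommand{\br}{\overset{\overset{\textstyle\circ}{|}}{\circ}\!-\!}

\title{Weyl groups, cusps and the Siegel problem\\ in seventeen dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
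We show that the automorphism group of the even unimodular Lorentzian lattice $\II_{17,1}$ gives the unique non-compact hyperbolic $17$-orbifold of least volume, and that this orbifold is smaller than every non-compact hyperbolic orbifold of lower dimension. Arithmeticity is not assumed. The proof studies the Weyl groups that must act on the cusp lattices of a very small orbifold.
\end{abstract}

\section*{Introduction}

This paper begins with an elementary fact: a lattice that is invariant under a large Weyl group contains a copy of its root lattice. It ends with the smallest non-compact hyperbolic orbifold of dimension seventeen.

The \emph{Siegel problem} asks for the least volume of a hyperbolic $n$-orbifold, and the weak Siegel problem asks the same of manifolds. Everitt and Howlett \cite{EH} used the action of a Weyl group on its root lattice to construct small manifolds in dimensions up to eight, which gives upper bounds in the weak problem. We use the same action to prove a lower bound in the original one.

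Exact solutions are scarce. Siegel \cite{Siegel} dealt with $n=2$, and Gehring, Marshall and Martin \cite{GM,MM} with $n=3$. For non-compact orbifolds the minimum was found by Meyerhoff \cite{Meyerhoff} when $n=3$, by Hild and Kellerhals \cite{HK} when $n=4$, and by Hild \cite{Hild} when $n\le 9$. We know of no solution in a higher dimension.

Much more is known about \emph{arithmetic} orbifolds, for which Belolipetsky and Emery \cite{Bel04,BE} found the minimum in every dimension $n\ge4$. As $n$ increases their non-compact minima first fall and eventually grow super-exponentially, and the least of them all occurs at $n=17$. Emery \cite{Emery} showed that it comes from the lattice $\II_{17,1}$, whose automorphism group $\Gamma_0\subset\Isom\Hy^{17}$ has covolume
\begin{equation}\label{eq:v}
v=\frac{691\cdot 3617}{2^{39}\cdot 3^{10}\cdot 5^4\cdot 7^2\cdot 11\cdot 13\cdot 17}\,\zeta(9)=1.0362\ldots\times10^{-18}.
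\end{equation}
Minimal volume orbifolds are conjectured to be arithmetic (see \cite{Bel14}), so $\Hy^{17}/\Gamma_0$ is expected to be the smallest hyperbolic orbifold of any dimension. We prove that it is the smallest among all non-compact orbifolds of dimension at most $17$, arithmetic or not. In particular this solves the non-compact Siegel problem for $n=17$. We prove nothing about compact orbifolds or about $n>17$, and the exact minima for $10\le n\le16$ remain open.

The outline of the argument is that of Meyerhoff and Hild, with horoball methods going back to Adams \cite{Adams}. One bounds the volume of a maximal cusp by B\"or\"oczky's theorem, lists the possible cusp groups, and examines an element that exchanges two tangent horoballs. In dimension $17$ the packing bound is off by a factor of more than a hundred even for $\Gamma_0$, so it leaves many cusp groups in play. Two further steps dispose of them. First, a small cusp of type $D$ forces the existence of a \emph{different} cusp, of type $E_8$. Second, an affine Weyl group confines all large horoballs to the points of its weight lattice, and this gives much better volume estimates than the general packing bound.

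Section \ref{sec:prelim} collects the results that we quote. Sections \ref{sec:lattices} and \ref{sec:cusp} contain the lemmas on root lattices and horoballs, and \S\ref{sec:small} applies them to a group of covolume at most $v$. The main result is Theorem \ref{thm:main} in \S\ref{sec:main}, where we also deduce a sharp bound on the number of symmetries of a hyperbolic manifold.

\section{Preliminaries on reflection groups and cusps}\label{sec:prelim}

Throughout, $N=n-1$ and $\Hy^n$ is the upper half space $\R^N\times(0,\infty)$. A \emph{cusped group} is a discrete subgroup of $\Isom\Hy^n$ whose quotient is non-compact and of finite volume. The word lattice is kept for lattices in Euclidean space.

\subsection{Weyl groups}\label{sub:weyl}

A general reference is \cite{Bourbaki}. Let $R\subset\R^N$ be an irreducible root system of type $A$, $D$ or $E$ and rank $m$, with roots of length $t$. Its Weyl group $W(R)$ acts trivially on $R^\perp$. For any reflection group $W$ we write $W^+$ for the subgroup of orientation preserving elements. Put $\langle\alpha,z\rangle=2(\alpha,z)/(\alpha,\alpha)$, and let $s_\alpha$ be the reflection in $\alpha$. The span of $R$ contains the root lattice $Q=\Z R$ and the weight lattice $P$, which consists of the $z$ with $\langle\alpha,z\rangle\in\Z$ for all $\alpha\in R$. We have
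\begin{equation}\label{eq:P}
\covol P=(t/\sqrt2)^m/\sqrt f,
\end{equation}
where the index of connection $f=[P:Q]$ is $17$ for $A_{16}$, $4$ for $D_m$ and $1$ for $E_8$.

The affine Weyl group $\widetilde W(R)=Q\rtimes W(R)$ is generated by the reflections $s_0,\dots,s_m$ in the walls of an alcove. If $c$ lies in the alcove and $s_i$ moves it a distance $a_it$, then $\sum m_ia_i=1$, where the $m_i$ are positive integers depending only on $R$. If some $a_i=1$ then $c\in P$.

The group $W^+(E_8)$ is perfect. It is a double cover of the simple group $O_8^+(2)$ of order $174182400$, and it has no proper subgroup of index less than $120$ \cite{Atlas}. For $m\ge9$ the group $W^+(D_m)=(\Z/2)^{m-1}\rtimes\Alt_m$ is perfect, and its only simple quotient is $\Alt_m$. So none of these groups has a proper normal subgroup of index less than $5000$.

Let $\Delta$ be the Coxeter symbol
$$
\nd\nd\br\nd\nd\nd\nd\nd{\bullet}\!-\!\nd\nd\nd\nd\nd\br\nd{\circ}
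$$
Vinberg \cite{Vinberg} showed that $W(\Delta)$ is the reflection subgroup of $\Gamma_0$, and that $\Gamma_0=W(\Delta)\rtimes\Z/2$; see also \cite[Chapter 27]{CS}. The fundamental polytope has two ideal vertices, of types $\widetilde E_8\sqcup\widetilde E_8$ and $\widetilde D_{16}$. Put the first at $\infty$. Then the white nodes generate the affine Weyl group of $\Lambda_0=E_8\perp E_8$, with roots of length $1$, and the black node is the inversion $\sigma$ in the unit sphere about the origin. The stabilizer of $\infty$ in $\Gamma_0$ is the full group $\Lambda_0\rtimes(W(E_8)\wr\Z/2)$ of Euclidean isometries of the set $\Lambda_0$.

\subsection{Finite rational matrix groups}\label{sub:finite}

The maximal finite subgroups of $\GL_k(\Q)$ are known for $k\le16$; see \cite{NP} and the references there. We need only their orders. The largest order $M_k$ of a finite subgroup of $\GL_k(\Q)$ is $2^kk!=|W(B_k)|$ for $11\le k\le16$, and for $k\le8$ it is given by
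$$
\begin{array}{c|cccccccc}
k&1&2&3&4&5&6&7&8\\\hline
M_k&2&12&48&1152&3840&103680&2903040&696729600
\end{array}
$$
Here $M_8=|W(E_8)|$, and every maximal finite subgroup of $\GL_8(\Q)$ other than $W(E_8)$ has order at most $|W(B_8)|=10321920$. Since $M_8/|W(B_8)|<120$, it follows that
\begin{equation}\label{eq:eight}
\text{if $G\subset\GL_8(\Q)$ is finite and $|G|>|W(B_8)|$, then $W^+(E_8)\subset G\subset W(E_8)$}
\end{equation}
up to conjugacy.

For $9\le k\le16$, leave aside $W(B_k)$, and when $k=16$ leave aside also $W(E_8)\wr\Z/2$ and $\pm W(A_{16})$. The remaining irreducible maximal finite subgroups of $\GL_k(\Q)$ have order less than $M_k'$, where
$$
\begin{array}{c|cccccccc}
k&9&10&11&12&13&14&15&16\\\hline
M'_k&10^7&10^8&10^9&3\cdot10^{10}&2\cdot10^{11}&2\cdot10^{13}&5\cdot10^{13}&5\cdot10^{13}
\end{array}
$$
The largest of them are $(\pm W(E_6))\wr\Z/2$, $W(E_7)\wr\Z/2$ and $W(F_4)\wr\Sym_4$ for $k=12,14,16$, and $\pm W(A_k)$ otherwise.

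\subsection{Cusps and packings}\label{sub:cusps}

Let $\delta_k$ be the greatest number of points per unit volume in a subset of $\R^k$ whose points are at least $1$ apart. The $\delta_k$ do not decrease with $k$, and
\begin{equation}\label{eq:delta}
\delta_0=\delta_1=1,\qquad\delta_8=16,\qquad\delta_{15}<3300,\qquad\delta_{16}<7750.
\end{equation}
The value of $\delta_8$ is due to Viazovska \cite{Viazovska}. The last two are Rogers' bounds $0.09735$ and $0.11774$ on the centre density, multiplied by $2^k$; see \cite[Chapter 1]{CS}.

Let $\Gamma$ be a cusped group with a parabolic fixed point at $\infty$. The stabilizer $\Gamma_\infty$ is a crystallographic group on $\R^N$. Let $\Lambda$ be its lattice of translations and $F=\Gamma_\infty/\Lambda\subset O(N)$ its \emph{point group}. Choose coordinates so that $B=\{\text{height}\ge1\}$ is the largest horoball at $\infty$ whose distinct $\Gamma$-images have disjoint interiors. Each image other than $B$ is a Euclidean ball, tangent to $\R^N$ at a \emph{base point} $c$ and of diameter $D(c)\le1$. Equality holds for some $c$, and such base points are called \emph{full-sized}. Disjointness gives:
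\begin{equation}\label{eq:sep}
\text{distinct points of the orbit $\Gamma_\infty c$ are at least $D(c)$ apart.}
\end{equation}
In particular the non-zero vectors of $\Lambda$ have length at least $1$. We measure the cusp by
$$
\kappa=|F|/\covol\Lambda,\qquad\text{so that}\qquad\vol(B/\Gamma_\infty)=\frac1{N\kappa}.
$$

We use two lower bounds for $\covol\Gamma$. The first is B\"or\"oczky's theorem \cite{Boroczky}, in the form used in \cite{Kellerhals,Hild}:
\begin{equation}\label{eq:bor}
\covol\Gamma\ge\frac1{d_nN\kappa}.
\end{equation}
Here $d_n\le1$ is the proportion of a regular ideal $n$-simplex that is covered by $n+1$ mutually tangent horoballs at its vertices. To estimate it, place the simplex above a regular Euclidean $N$-simplex $S$ of side $1$. Each horoball meets it in volume $\vol(S)/N$. Its floor has height $h$, where $h^2=\frac12(1-\sum\beta_i^2)$ in barycentric coordinates on $S$, and its volume is $\frac1N\int_Sh^{-N}$. The mean of $h^2$ over $S$ is $(n-1)/(2n+2)$. By Jensen's inequality,
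\begin{equation}\label{eq:dn}
\frac1{d_n}\ge\frac1{n+1}\Bigl(\frac{2n+2}{n-1}\Bigr)^{N/2}.
\end{equation}

The second bound comes from the Ford domain. The point at height $h$ above $z\in\R^N$ is nearer to $B$ than to the horoball at $c$ exactly when $h^2>D(c)-|z-c|^2$. The set of points nearer to $B$ than to all its other images embeds in $\Hy^n/\Gamma$, modulo $\Gamma_\infty$. Suppose then that $\eta>0$, and that for a proportion $\theta$ of the points $z\in\R^N/\Lambda$ we have $D(c)-|z-c|^2\le\eta$ for every base point $c$. Integrating over heights above $\sqrt\eta$ gives
\begin{equation}\label{eq:ford}
\covol\Gamma\ge\frac{\theta\,\eta^{-N/2}}{N\kappa}.
\end{equation}

\section{Technical results on root lattices}\label{sec:lattices}

In this section and the next, $R$ has type $A_{16}$, $E_8$ or $D_m$ with $m\ge9$. We work with rotation subgroups because the groups to which the results are applied need not contain reflections.

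\begin{lemma}\label{lem:roots}
Let $\Lambda\subset\R^N$ be a lattice that is invariant under $W^+(R)$ and has no non-zero vector shorter than $1$. Then $R$ can be rescaled so that $R\subset\Lambda$ and the orthogonal projection of $\Lambda$ to the span of $R$ lies in $P$. With this scaling $t\ge1$ and
$$
\covol\Lambda\ge\covol P/\delta_{N-m}.
$$
If $R$ has type $E_8$ then $Q$ is an orthogonal summand of $\Lambda$.
\end{lemma}

We always scale $R$ in this way, and call $t$ the \emph{scale} of $R$ in $\Lambda$.

\begin{proof}
The group $W^+(R)$ is transitive on $R$. Given a root $\alpha$, choose a root $\gamma$ with $\langle\gamma,\alpha\rangle=-1$, and two roots $\beta,\beta'$ orthogonal to $\alpha$, to $\gamma$ and to each other. For $\lambda\in\Lambda$,
$$
(1-s_\gamma s_{\beta'})(1-s_\alpha s_\beta)\lambda=-\langle\alpha,\lambda\rangle\gamma\in\Lambda .
$$
So the line through $\gamma$, and hence through every root, meets $\Lambda$ non-trivially. Rescale $R$ so that each root generates the intersection of its line with $\Lambda$. The same formula then shows that $\langle\alpha,\lambda\rangle\in\Z$.

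The covolume of $\Lambda$ is the product of the covolumes of its projection and of $\Lambda\cap R^\perp$, which gives the inequality. In type $E_8$ we have $P=Q\subset\Lambda$, which gives the last statement.
\end{proof}

\begin{lemma}\label{lem:orbit}
If the projection of $c\in\R^N$ to the span of $R$ does not lie in $P$, then some element of $\widetilde W^+(R)$ moves $c$ a non-zero distance at most $t/2$.
\end{lemma}

\begin{proof}
We may assume that $c$ lies in the span of $R$ and, as $\widetilde W^+(R)$ is normal in $\widetilde W(R)$, in the alcove. No $a_i$ equals $1$. Since $\sum m_ia_i=1$, there is an $i$ with $0<a_i\le\frac12$. If some $a_j=0$, then $s_is_j$ moves $c$ a distance $a_it$. Otherwise $c$ has trivial stabilizer. There are at least nine walls, so the two smallest coordinates satisfy $a_i+a_j\le\frac29$, and $s_is_j$ moves $c$ at most $2t/9$.
\end{proof}

The next result supplies the Weyl groups.

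\begin{proposition}\label{prop:large}
Let $N\le16$ and let $G\subset O(N)$ be a finite group that preserves a lattice, with $|G|>2.8\times10^{14}$. Then one of the following holds, where $G'$ denotes a finite rational matrix group on a complement to the span of the roots.
\begin{description}
\item[(A).] $N=16$ and $W^+(A_{16})\subset G\subset\pm W(A_{16})$.
\item[(D).] $W^+(D_m)\subset G\subset W(B_m)\times G'$ for some $m\ge9$.
\item[(E).] $W^+(E_8)\subset G$, and either $G\subset W(E_8)\times G'$, or $N=16$ and $G\subset W(E_8)\wr\Z/2$.
\end{description}
\end{proposition}

\begin{proof}
We use the following remark. Let $G\subset H\times G'$ have index less than $5000$, and suppose that the projection of $G$ to $H$ contains $Y=W^+(D_m)$ or $W^+(E_8)$. Then $G$ itself contains $Y$. For $G\cap H$ is normal in the projection and has index less than $5000$ in $H$, so \S\ref{sub:weyl} applies to $G\cap Y$.

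Split the rational representation of $G$ into irreducibles. Let $m$ be the largest dimension that occurs, and let $H$ be a maximal finite subgroup of $\GL_m(\Q)$ containing the projection of $G$ to such a summand. Then $G\subset H\times G'$ with $|G'|\le M_{16-m}$, where $M_0=1$.

Suppose that $m\ge9$. The tables give $M'_mM_{16-m}\le2.4\times10^{14}$, so $H$ is $\pm W(A_{16})$, $W(B_m)$ or $W(E_8)\wr\Z/2$. In the first case $G$ has index at most $2$, and (A) holds.

Let $H=W(B_m)$. The index of $G$ in $H\times G'$ is less than $4900$ if $m=16$, less than $310$ if $m=14$ or $15$, and less than $9$ if $m\le13$. The image of $G$ in $\Sym_m$ is transitive, by irreducibility. We claim that it contains $\Alt_m$. For $m\le13$ this holds for any subgroup of index less than $m$. For $m=14,15,16$ an imprimitive group has index at least $1716$, $126126$, $6435$ respectively. A primitive group not containing $\Alt_m$ has index at least $\lfloor(m+1)/2\rfloor!\ge5040$, by Bochert's theorem \cite[Theorem 3.3B]{DM}. This proves the claim.

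The sign changes in the projection of $G$ now form an $\Alt_m$-submodule of $(\Z/2)^m$ of index less than $2^{m-1}$. They therefore include all the even sign changes, and the projection contains $W^+(D_m)$. By the remark, (D) holds.

There remain the cases $m\le8$, when we put $G_0=G$, and $H=W(E_8)\wr\Z/2$, when we put $G_0=G\cap W(E_8)^2$. In both, $|G_0|>1.4\times10^{14}$ and the irreducible summands of $G_0$ have dimension at most $8$. Suppose that all the projections of $G_0$ to these summands have order at most $|W(B_8)|$. Running through the partitions of $16$ then gives $|G_0|\le|W(B_8)|^2<1.1\times10^{14}$, a contradiction. So by \eqref{eq:eight} one projection lies between $W^+(E_8)$ and $W(E_8)$. The index of $G_0$ in the corresponding product $W(E_8)\times G'$ is at most $M_8^2/|G_0|<3500$. By the remark, (E) holds.
\end{proof}

\section{Weyl groups at a cusp}\label{sec:cusp}

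We return to the notation of \S\ref{sub:cusps}. Let $x$ be a full-sized base point, which we take as the origin of $\R^N$. Let $X=\Gamma_\infty x$ be its orbit and $G_x$ its stabilizer in $\Gamma_\infty$. We identify $G_x$ with its image in $F$. The set $X$ consists of $[F:G_x]$ cosets of $\Lambda$, so if $\dens X$ is its number of points per unit volume, then
\begin{equation}\label{eq:kappa}
\kappa=|G_x|\dens X\le|G_x|\,\delta_N .
\end{equation}

\begin{lemma}\label{lem:confine}
Suppose that $W^+(R)\subset G_x$, and let $t$ be the scale of $R$ in $\Lambda$.
\begin{description}
\item[(i).] Every base point $c$ with $D(c)>t/2$ projects into $P$.
\item[(ii).] If $t<2$ then $\dens X\le\delta_{N-m}/\covol P$.
\end{description}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:roots} we have $\widetilde W^+(R)\subset\Gamma_\infty$. Part (i) now follows from Lemma \ref{lem:orbit} and \eqref{eq:sep}. If $t<2$ then $X$ projects into $P$, and the points of each fibre are at least $1$ apart. This gives (ii).
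\end{proof}

Choose $g\in\Gamma$ taking the horoball at $x$ to $B$. The inversion $\sigma$ in the unit sphere exchanges these two horoballs, so $g\sigma$ preserves $B$ and is a Euclidean isometry. Thus
$$
g=\tau_{x'}A\sigma,
$$
where $A\in O(N)$ and $\tau_w$ denotes translation by $w$. The base point $x'=g(\infty)$ is full-sized. Since $G_x$ commutes with $\sigma$, conjugation by $g$ gives $G_{x'}=AG_xA^{-1}$ as subgroups of $F$.

The following is a version of the classical restriction on discrete groups generated by two parabolic elements; compare \cite{Knapp}.

\begin{lemma}\label{lem:two}
Suppose that $W^+(R)\subset G_x$, and let $t$ and $t'$ be the scales of $R$ and $AR$ in $\Lambda$. Then either $tt'\ge2$, or $t=t'=1$. In the second case $\Gamma$ contains the rotation subgroup of the group generated by $\widetilde W(R)$ and $\sigma$.
\end{lemma}

\begin{proof}
Let $u$ be a unit vector along a root of $R$. Then $tu$ and $t'Au$ lie in $\Lambda$, so $\Gamma$ contains $T=\tau_{tu}$ and $U=g^{-1}\tau_{-t'Au}\,g=\sigma\tau_{-t'u}\sigma$. These belong to the copy of $\Isom\Hy^2$ that is generated by the reflections in hyperplanes orthogonal to the vertical plane over $\R u$. On this plane they act by
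$$
T=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad U=\begin{pmatrix}1&0\\-t'&1\end{pmatrix}.
$$
An element of $\langle T,U\rangle$ with lower left entry $c\ne0$ takes $B$ to a horoball of diameter $1/c^2$, so $|c|\ge1$. The same argument with the horoball $\sigma B$ at $x$ shows that a non-zero upper right entry has absolute value at least $1$.

Put $y=tt'$. The matrix $TU$ has trace $2-y$, so the off-diagonal entries of $(TU)^2$ are $t(2-y)$ and $-t'(2-y)$. Hence $y=2$ or $y(2-y)^2\ge1$. The function $y(2-y)^2$ equals $1$ at $y=1$ and is decreasing on $[1,2]$. So either $y\ge2$ or $y=1$, and $y=1$ forces $t=t'=1$.

In the second case $TUT=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)=\sigma s_u$. This element and $\widetilde W^+(R)$ generate the stated group.
\end{proof}

When $t=1$, the unit sphere is orthogonal to the walls of the alcove that pass through the origin. The remaining wall is at distance $\frac12$ from the origin and meets the sphere at an angle $\pi/3$. So $\widetilde W(R)$ and $\sigma$ generate a Coxeter group, whose symbol is that of $\widetilde W(R)$ with one further node joined to the affine node.

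\section{The cusps of a very small orbifold}\label{sec:small}

In this section $\Gamma\subset\Isom\Hy^n$ is a cusped group with $2\le n\le17$ and
$$
\covol\Gamma\le v<1.037\times10^{-18}.
$$
The estimates that follow apply to \emph{every} cusp of $\Gamma$, each placed at $\infty$ and normalized as in \S\ref{sub:cusps}.

If $N\le12$, then \eqref{eq:bor} with $d_n\le1$ gives $\kappa>8\times10^{16}$, while \eqref{eq:kappa} gives $\kappa\le M_{12}\delta_{15}<7\times10^{15}$. So $N\ge13$. For $N=13,14,15,16$ the right side of \eqref{eq:dn} exceeds $15.2$, $20.3$, $27.2$, $36.4$ respectively. Hence by \eqref{eq:bor},
\begin{equation}\label{eq:big}
\kappa>1.1\times10^{18}\quad(13\le N\le15),\qquad\qquad\kappa>2.19\times10^{18}\quad(N=16).
\end{equation}
By \eqref{eq:kappa} and \eqref{eq:delta} we get $|F|\ge|G_x|>2.8\times10^{14}$ for every full-sized $x$. So Proposition \ref{prop:large} applies to both groups. Also $|F|\le M_N$, with $M_{15}<4.3\times10^{16}$ and $M_{16}<1.372\times10^{18}$, so that
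\begin{equation}\label{eq:covol}
\covol\Lambda=|F|/\kappa<0.63 .
\end{equation}

\begin{lemma}\label{lem:D}
Let $x$ be full-sized. Then $G_x$ is not of type {\rm(A)}. If it is of type {\rm(D)}, then the scale of $D_m$ in $\Lambda$ is less than $\sqrt2$.
\end{lemma}

\begin{proof}
Let $W^+(R)\subset G_x$ be the subgroup given by (A) or (D), and let $t$ be the scale of $R$. If $t\ge2$, then Lemma \ref{lem:roots} and \eqref{eq:P} give
$$
\covol\Lambda\ge\frac{2^{m/2}}{16\sqrt f}>0.7,
$$
contrary to \eqref{eq:covol}. So $t<2$, and Lemma \ref{lem:confine}(ii) with \eqref{eq:kappa} gives
\begin{equation}\label{eq:upper}
\kappa\le|G_x|\,\delta_{N-m}\sqrt f\,(\sqrt2/t)^m .
\end{equation}
In type (A) the right side is at most $2\cdot17!\cdot\sqrt{17}\cdot2^8<8\times10^{17}$, contrary to \eqref{eq:big}.

Now take type (D), and suppose that $t\ge\sqrt2$. Then $\kappa\le2|G_x|\delta_{N-m}$. If $m\le14$, then $|G_x|\le2^mm!\,M_{16-m}<1.8\times10^{16}$ and $\delta_{N-m}\le16$. If $m=15$, then $|G_x|<8.6\times10^{16}$ and $\delta_{N-m}=1$. Both contradict \eqref{eq:big}, so $m=N=16$.

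Write $t=s\sqrt2$ with $s\ge1$, and choose coordinates in which the roots are $s(\pm e_i\pm e_j)$. Then
$$
P=s\Z^{16}\cup\bigl(s\Z^{16}+\tfrac s2(1,\dots,1)\bigr),
$$
and $X$ is a union of $j$ of the four cosets of $Q$ in $P$. So $\kappa=\frac j2|G_x|s^{-16}$. Since $2M_{16}<2.75\times10^{18}$, the bound \eqref{eq:big} forces $j=4$, $G_x=W(B_{16})$ and $s<1.015$. As $|F|\le M_{16}$ we have $F=G_x$. Hence $\Lambda=P$ and $\Gamma_\infty=P\rtimes W(B_{16})$.

We exclude this case by means of \eqref{eq:ford}, with $\eta=0.52$. The group $\Gamma_\infty$ contains the reflections in all the hyperplanes $z_i\in\frac s2\Z$. So by \eqref{eq:sep} a base point $c\notin\frac s2\Z^{16}$ has $D(c)\le s/2<\eta$. By Lemma \ref{lem:confine}(i) a base point $c\notin P$ has $D(c)\le t/2<0.72$. Hence $D(c)-|z-c|^2>\eta$ is possible only when $z$ is within $\sqrt{0.48}$ of $P$ or within $\sqrt{0.2}$ of $\frac s2\Z^{16}$. The proportion of such $z$ is at most
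$$
\frac{\pi^8}{8!}\bigl(2\cdot0.48^8+2^{16}\cdot0.2^8\bigr)<0.05 .
$$
Therefore
$$
\covol\Gamma\ge\frac{0.95\cdot0.52^{-8}}{16\cdot2.75\times10^{18}}>4\times10^{-18},
$$
a contradiction.
\end{proof}

We do not try to exclude the cusps of type (D) that remain, and indeed $\Gamma_0$ has one. They are used to find another cusp.

\begin{proposition}\label{prop:exists}
The group $\Gamma$ has a cusp whose point group contains $W^+(E_8)$.
\end{proposition}

\begin{proof}
Take any cusp and a full-sized $x$. If $G_x$ is of type (E) there is nothing to prove. Otherwise it is of type (D), and so is $G_{x'}=AG_xA^{-1}$. By Lemma \ref{lem:D}, applied at $x$ and at $x'$, the scales $t$ and $t'$ of $D_m$ and $AD_m$ are both less than $\sqrt2$. By Lemma \ref{lem:two} they equal $1$, and $\Gamma$ contains the rotation subgroup of the Coxeter group described after that lemma.

In the symbol of this group, consider the branch node adjacent to the affine node. It has an arm of length $1$, an arm of length $2$ that ends in $\sigma$, and an arm of length $m-3\ge5$. So the symbol contains $\widetilde E_8$. The corresponding nine reflections fix a point at infinity, and they act on its horospheres as $\widetilde W(E_8)$. This point is a parabolic fixed point of $\Gamma$, and its point group contains $W^+(E_8)$.
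\end{proof}

\begin{proposition}\label{prop:shape}
Suppose that the point group $F$ at $\infty$ contains $W^+(E_8)$. Then $n=17$ and, in suitable coordinates, $\Lambda=\Lambda_0$, the full-sized base points are the points of $\Lambda_0$, and $W^+(\Delta)\subset\Gamma$.
\end{proposition}

\begin{proof}
\emph{The point group.} By \S\ref{sub:weyl}, every homomorphism from $W^+(E_8)$ to $\Sym_{17}$, to an abelian group, or to a group of order at most $M_7$ is trivial. So $F$ is not of type (A) or (D), and must be of type (E).

Lemma \ref{lem:roots} gives $\covol\Lambda\ge2^{-8}$, so $|F|\ge\kappa/256$. If $N\le15$ this exceeds $4.2\times10^{15}$, whereas $|F|\le M_8M_7<2.1\times10^{15}$. So $N=16$ and $|F|>8.5\times10^{15}$.

If $F\subset W(E_8)\times G'$, then both projections of $F$ have order greater than $|F|/M_8-1>1.2\times10^7$. Otherwise $F\cap W(E_8)^2$ has index $2$ in $F$. Its two projections are then isomorphic, so each has order at least $(|F|/2)^{1/2}>6\times10^7$. In either case \eqref{eq:eight} applies to both projections. With the remark in the proof of Proposition \ref{prop:large}, this gives
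$$
Y_1\times Y_2\subset F\subset W(E_8)\wr\Z/2,
$$
where $Y_i=W^+(R_i)$ for two orthogonal root systems $R_1,R_2$ of type $E_8$.

By Lemma \ref{lem:roots} we have $\Lambda=Q_1\perp Q_2$, with scales $t_1\le t_2$ say. Then $\kappa=256|F|/(t_1t_2)^8$. We have $|F|\le2M_8^2$, and $|F|\le M_8^2$ if $t_1\ne t_2$, since the summands cannot then be exchanged. So \eqref{eq:big} gives
\begin{equation}\label{eq:scales}
(t_1t_2)^8<114,\qquad\text{and}\qquad(t_1t_2)^8<57\quad\text{if }t_1\ne t_2 .
\end{equation}

\emph{The full-sized base points.} Let $x$ be any one of them. The group $F$ acts by affine maps on the torus $\R^{16}/\Lambda$, which is a product of two $8$-dimensional tori. The subgroup $Y_1$ acts on the second factor by translations, and hence trivially, as it is perfect. So the $Y_1$-orbit of $x$ lies in a translate of the first factor. By \eqref{eq:sep} it has at most $\delta_8\covol Q_1=t_1^8<120$ points, and therefore only one. The same argument applies to $Y_2$. Thus $Y_1\times Y_2\subset G_x$ for every full-sized $x$. Fix one as the origin.

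\emph{The scales.} The perfect group $A(Y_1\times Y_2)A^{-1}$ lies in $F$, so it equals $Y_1\times Y_2$. Hence $A$ preserves or exchanges the spans of $R_1$ and $R_2$. If it takes the span of $R_i$ to that of $R_j$, then by Lemma \ref{lem:roots} the scale of $AR_i$ is $t_j$.

If $A$ exchanges the spans, then Lemma \ref{lem:two} and \eqref{eq:scales} give $t_1=t_2=1$. If it preserves them, then each $t_i$ is either $1$ or at least $\sqrt2$. By \eqref{eq:scales} the only possibility other than $t_1=t_2=1$ is
$$
t_1=1,\qquad\sqrt2\le t_2<1.66 .
$$
Suppose that this holds, and write $t=t_2$. Consider the points $z=(z_1,z_2)$ for which each $z_i$ is at least $\frac12$ from $Q_i$. The balls of radius $\frac12$ about the points of $Q_i$ are disjoint and have density $\pi^4/(384t_i^8)$. So these $z$ make up a proportion
$$
\theta=\Bigl(1-\frac{\pi^4}{384}\Bigr)\Bigl(1-\frac{\pi^4}{384\,t^8}\Bigr)>0.73 .
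$$
For such a $z$ and any base point $c=(c_1,c_2)$, Lemma \ref{lem:confine}(i) gives
$$
D(c)-|z-c|^2\le
\begin{cases}
\frac12&\text{if }c_1\notin Q_1,\\
\frac t2-\frac14&\text{if }c_1\in Q_1\text{ and }c_2\notin Q_2,\\
1-\frac14-\frac14&\text{if }c\in\Lambda .
\end{cases}
$$
So \eqref{eq:ford} holds with $\eta=\max(\frac12,\frac t2-\frac14)$. For $\sqrt2\le t<1.66$ we have $t/\eta\ge2\sqrt2$. Also $\kappa\le256M_8^2/t^8<1.25\times10^{20}/t^8$. Therefore
$$
\covol\Gamma\ge\frac{0.73\,(2\sqrt2)^8}{16\cdot1.25\times10^{20}}>1.4\times10^{-18},
$$
a contradiction.

Thus $t_1=t_2=1$ and $\Lambda=\Lambda_0$. By Lemma \ref{lem:confine}(i), applied to $R_1$ and $R_2$, the full-sized base points are exactly the points of $\Lambda_0$. By Lemma \ref{lem:two}, $\Gamma$ contains $\sigma s$ for every reflection $s$ in $\widetilde W(R_1)$ or $\widetilde W(R_2)$. These elements generate $W^+(\Delta)$.
\end{proof}

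\section{The smallest orbifold, and symmetries of manifolds}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $2\le n\le17$, and let $\Gamma\subset\Isom\Hy^n$ be a discrete group with non-compact quotient. Then
$$
\vol(\Hy^n/\Gamma)\ge\frac{691\cdot 3617}{2^{39}\cdot 3^{10}\cdot 5^4\cdot 7^2\cdot 11\cdot 13\cdot 17}\,\zeta(9).
$$
Equality holds if and only if $n=17$ and $\Gamma$ is conjugate to the group $\Gamma_0$ of automorphisms of $\II_{17,1}$.
\end{theorem}

\begin{proof}
Suppose that $\covol\Gamma\le v$. By Propositions \ref{prop:exists} and \ref{prop:shape} we have $n=17$. After conjugation, $W^+(\Delta)\subset\Gamma$ and the group $\Gamma_\infty$ preserves the set $\Lambda_0$. So $\Gamma_\infty\subset\Gamma_0$ by \S\ref{sub:weyl}.

The group $W^+(\Delta)$ has finite covolume, so it has finite index in $\Gamma$, and the two groups have the same parabolic fixed points. These points form two orbits under $W(\Delta)$. Each is a single orbit under $W^+(\Delta)$, because the stabilizers contain reflections. At a point of the orbit not containing $\infty$, the point group of $\Gamma$ contains $W^+(D_{16})$, whose order is divisible by $13$. The order of the point group at $\infty$ divides $2|W(E_8)|^2$, which is not divisible by $13$. So no element of $\Gamma$ takes $\infty$ into the other orbit. It follows that
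$$
\Gamma=W^+(\Delta)\,\Gamma_\infty\subset\Gamma_0 .
$$
Since $\covol\Gamma\le v=\covol\Gamma_0$, we conclude that $\Gamma=\Gamma_0$.
\end{proof}

Siegel's solution for $n=2$ lies behind the Hurwitz bound on the number of automorphisms of a surface. Theorem \ref{thm:main} has the same kind of consequence.

\begin{corollary}
Let $M=\Hy^n/\Pi$ be a non-compact hyperbolic manifold of finite volume, with $2\le n\le17$. Then
$$
|\Isom M|\le\vol(M)/v .
$$
Equality holds if and only if $n=17$ and $\Pi$ is conjugate to a normal subgroup of $\Gamma_0$. It holds for infinitely many manifolds.
\end{corollary}

\begin{proof}
The normalizer $\Gamma$ of $\Pi$ in $\Isom\Hy^n$ is a cusped group, and $\Isom M\cong\Gamma/\Pi$. So $\covol\Gamma=\vol(M)/|\Isom M|$, and Theorem \ref{thm:main} gives the inequality and the case of equality. For each prime $p\ge3$, the kernel of the action of $\Gamma_0$ on $\II_{17,1}/p\,\II_{17,1}$ is normal, and it is torsion free by Minkowski's lemma. The indices of these kernels are unbounded, so they give infinitely many examples.
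\end{proof}

\end{document}
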